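\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Gaussian matrices with arbitrary covariance]{On the norm of Gaussian random matrices\\ with arbitrary covariance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a random matrix with centered, jointly Gaussian entries. If the entries are independent, the solution of Lata{\l}a's conjecture determines $\E\|X\|$ up to universal constants. We prove two-sided, dimension-free estimates that require no independence. Let $v(X)^2$ be the norm of the covariance matrix of the entries. Up to an additive term $v(X)$, which carries no logarithm, $\E\|X\|$ is given by the matrix variance together with Sudakov's lower bound. Moreover, $\E\|X\|+v(X)$ is invariant, up to universal constants, under permutations of the three indices of the coefficient tensor of $X$. Lata{\l}a's conjecture is a special case, and it extends to matrices with independent columns of arbitrary covariance. For independent entries, we also prove a two-sided Chevet theorem that holds for every variance profile, all unconditional norms, and tensors of every order.
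\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Let $X$ be a real $d_1\times d_2$ random matrix whose entries are centered and jointly Gaussian. Such a matrix can always be written as
\[
X=\sum_{k=1}^N g_kA_k,
\]
with deterministic matrices $A_k$ and independent standard Gaussian variables $g_k$. A basic problem in the theory of structured random matrices is to find the order of magnitude of the expected spectral norm $\E\|X\|$ from the covariance of the entries. In what follows $|\cdot|$ is the Euclidean norm, $g$ is a standard Gaussian vector of the appropriate dimension, and $\lesssim$, $\asymp$ and $C$ refer to universal constants.

The problem has a complete answer when the entries are independent. Lata{\l}a conjectured that the norm is then comparable to the length of the longest row. Van Handel \cite{vH17} gave several equivalent forms of the conjecture and proved it up to a factor $\sqrt{\log\log d}$. It was settled by Lata{\l}a, van Handel and Youssef.

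\begin{thm}[\cite{vH17,LvHY18}]
\label{thm:lvhy}
If $X$ is symmetric and its entries $X_{ij}\sim N(0,b_{ij}^2)$ are independent for $i\ge j$, then
\[
\E\|X\|\asymp \E\max_i\sqrt{\sum_j b_{ij}^2g_j^2}\asymp\|\E X^2\|^{1/2}+\E\max_{ij}|X_{ij}|.
\]
\end{thm}

The proof in \cite{LvHY18} uses moment estimates and a rearrangement of the rows and columns, and both steps rely on the entrywise structure. In \cite[section 4]{vH17} it was proposed that the middle expression should instead be explained by the geometry of the underlying Gaussian process. Such an explanation would not need to refer to entries at all. One may therefore ask whether Theorem~\ref{thm:lvhy} is an instance of a statement about all Gaussian matrices.

The general theory is usually phrased in terms of the parameters
\[
\sigma(X):=\max\big\{\|\E XX^*\|,\|\E X^*X\|\big\}^{1/2},\qquad v(X):=\|\mathrm{Cov}(X)\|^{1/2},
\]
where $\mathrm{Cov}(X)$ is the covariance matrix of the $d_1d_2$ entries. With $d=d_1+d_2$, the noncommutative Khintchine inequality gives $\sigma(X)\lesssim\E\|X\|\lesssim\sigma(X)\sqrt{\log d}$. Bandeira, Boedihardjo and van Handel \cite{BBvH23} proved that $\E\|X\|\lesssim\sigma(X)+v(X)(\log d)^{3/2}$. Bounds of this type show that the norm is of order $\sigma(X)$ once $v(X)/\sigma(X)$ is below a negative power of $\log d$. They depend on the dimension, and they do not determine the norm when it is larger than $\sigma(X)$, which is the regime that Theorem~\ref{thm:lvhy} describes.

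Our first main result extends the first equivalence in Theorem~\ref{thm:lvhy} to an arbitrary covariance.

\begin{thm}
\label{thm:main1}
Every centered Gaussian matrix satisfies
\[
\E\|X\|+v(X)\asymp\|\E XX^*\|^{1/2}+\E\bigg\|\sum_k A_k^*gg^*A_k\bigg\|^{1/2}.
\]
If $X$ is symmetric, the first term on the right may be omitted.
\end{thm}

In the setting of Theorem~\ref{thm:lvhy} we have $v(X)\le\sqrt2\max_{ij}b_{ij}$. The matrix $\sum_kA_kgg^*A_k$ has diagonal entries $\sum_jb_{ij}^2g_j^2$, and its quadratic form
\[
\sum_{i>j}b_{ij}^2(x_ig_j+x_jg_i)^2+\sum_ib_{ii}^2x_i^2g_i^2
\]
is at most twice that of its diagonal. Thus Lata{\l}a's conjecture follows at once. The content of Theorem~\ref{thm:main1} is a symmetry. The array $(A_k)_{ij}$ has three indices, and $X$ arises by contracting one of them with a Gaussian vector. The theorem says that it hardly matters which one. For independent entries, a different choice produces a matrix whose norm is evident.

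The second main result identifies the mechanism that controls the norm. Equip the product of the Euclidean unit balls of $\R^{d_1}$ and $\R^{d_2}$ with the natural distance $\|\langle x,Xy\rangle-\langle x',Xy'\rangle\|_{L^2}$. Let $N(\eps)$ be its covering numbers, and put
\[
S(X):=\sup_{\eps>0}\eps\sqrt{\log N(\eps)}.
\]
Sudakov's inequality states that $S(X)\lesssim\E\|X\|$. For a general Gaussian process such a single-scale bound is far from sharp, and all scales must be combined as in the majorizing measure theorem. For Gaussian matrices much less is needed.

\begin{thm}
\label{thm:main2}
Every nonzero centered Gaussian matrix satisfies
\[
\sigma(X)+S(X)\lesssim\E\|X\|\lesssim\big(\sigma(X)+S(X)\big)\log\bigg(2+\frac{v(X)}{\sigma(X)+S(X)}\bigg).
\]
In particular, $\E\|X\|+v(X)\asymp\sigma(X)+S(X)+v(X)$.
\end{thm}

When $v(X)\lesssim\sigma(X)$, the norm can therefore be large for just two reasons: the matrix is large on average, or there are many well separated test vectors at one scale. This condition holds for matrices with independent rows or independent columns. It also holds if each entry is $0$ or $\pm g_k$, and no variable occurs more than $C$ times the number of nonzero entries in the fullest row. This includes Toeplitz, Hankel, circulant and Latin square patterns with arbitrary signs. Some dependence on $v(X)$ is unavoidable, because without it the problem contains all Gaussian processes (Example~\ref{ex:ellipsoid}).

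These results give explicit formulas as soon as a little independence is present. The following extends the last expression in Theorem~\ref{thm:lvhy}.

\begin{thm}
\label{thm:main3}
Partition the rows and the columns of $X$ into groups, and suppose that the resulting blocks $X_{IJ}$ are independent. The sizes of the blocks and the covariances within them are arbitrary. Then
\[
\sigma(X)+\E\max_{I,J}\|X_{IJ}\|\lesssim\E\|X\|\lesssim\sigma(X)+\E\max_{I,J}\|X_{IJ}\|+v(X).
\]
In particular, if the columns $X_j\sim N(0,\Sigma_j)$ are independent and are ordered so that $\|\Sigma_1\|\ge\|\Sigma_2\|\ge\cdots$, then
\begin{align*}
\E\|X\|&\asymp\bigg\|\sum_j\Sigma_j\bigg\|^{1/2}+\E\max_j|X_j|\\
&\asymp\bigg\|\sum_j\Sigma_j\bigg\|^{1/2}+\max_j\sqrt{\operatorname{Tr}\Sigma_j}+\max_j\sqrt{\|\Sigma_j\|\log(j+1)}.
\end{align*}
\end{thm}

Thus Rudelson's inequality \cite{Rud99} holds without its logarithmic factor for independent Gaussian vectors of arbitrary covariances. Diagonal $\Sigma_j$ correspond to \cite{LvHY18}, and the rank one case was treated in \cite{vH18}.

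In the last part of the paper we keep the entries independent and change the norm. Here the known results concern particular spaces. The $\ell_p\to\ell_q$ norms were determined by Lata{\l}a and Strzelecka \cite{LS25} for $p\le2\le q$, and by Pellegrino and Teixeira \cite{PT26} for all $p,q$. A draft of Bednorz, Martynek and Meller \cite{BMM26} proposes constants independent of $p\le2\le q$. The Euclidean injective norm of tensors was determined by Dai and Wang \cite{DW26}, following \cite{Boe24}. We show that the deformed Gaussian process introduced in \cite{vH17} gives the correct answer for all unconditional norms at once.

\begin{thm}
\label{thm:main4}
Let the entries $X_{ij}\sim N(0,b_{ij}^2)$ be independent. Let $U\subset\R^{d_1}\times\R^{d_2}$ be nonempty, bounded, and invariant under changes of signs of the coordinates. Then
\[
\E\sup_{(x,y)\in U}\langle x,Xy\rangle\asymp
\E\sup_{(x,y)\in U}\sum_ig_ix_i\sqrt{\sum_jb_{ij}^2y_j^2}+
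\E\sup_{(x,y)\in U}\sum_jg_jy_j\sqrt{\sum_ib_{ij}^2x_i^2}.
\]
\end{thm}

For $b_{ij}\equiv1$ and a product set $U$, this is Chevet's formula \cite{Che78}. We will prove it for tensors of every order.

Our methods are geometric. The closest precedent for Theorems~\ref{thm:main1} and~\ref{thm:main2} is the chaining bound of \cite{vH18} for positive semidefinite coefficients $A_k$. We start from Talagrand's theorem that the Euclidean ball has partitions whose rescaled diameters are square summable \cite[section 4.1]{Tal14}. Square summable chaining estimates are also used, for independent entries, in \cite{BMM26}. To obtain a second square summable factor, we chain along the points of least norm in the convex hulls of the cells. The resulting inequality bounds each of the three Gaussian contractions of a tensor by elementary quantities and a small multiple of the other two, so that the three inequalities can be solved together.

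The chaining inequality is proved in section~\ref{sec:chain}. Theorems~\ref{thm:main1}, \ref{thm:main2} and~\ref{thm:main3} are deduced from it in section~\ref{sec:sym}. Section~\ref{sec:geom} contains the proof of Theorem~\ref{thm:main4}.

\section{Chaining}
\label{sec:chain}

We use notation that treats the three indices alike. Let $T$ be a trilinear form on a product $H_0\times H_1\times H_2$ of finite-dimensional Euclidean spaces. For $x\in H_i$, let $T_i(x)$ be the matrix of the bilinear form obtained by setting the $i$th argument equal to $x$. Let $K_i\subset H_i$ be the set of vectors obtained by fixing the other two arguments in their unit balls; for example, $K_0=\{T(\cdot,x,y):|x|,|y|\le1\}$. Define
\[
w_i:=\E\|T_i(g)\|,\qquad f_i:=\sup_{|x|\le1}\|T_i(x)\|_\HS,\qquad S_i:=\sup_{\eps>0}\eps\sqrt{\log N(K_i,|\cdot|,\eps)},
\]
where $N(K,\|\cdot\|,\eps)$ is the least size of an $\eps$-net in $K$. For $T(a,x,y)=\sum_ka_k\langle x,A_ky\rangle$, these quantities are
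\begin{equation}
\label{eq:dict}
\begin{gathered}
w_0=\E\|X\|,\qquad w_1=\E\bigg\|\sum_kA_k^*gg^*A_k\bigg\|^{1/2},\qquad S_0=S(X),\\
f_0=v(X),\qquad f_1=\|\E XX^*\|^{1/2},\qquad f_2=\|\E X^*X\|^{1/2}.
\end{gathered}
\end{equation}
This section is devoted to the following inequality.

\begin{thm}
\label{thm:key}
For every integer $\ell\ge1$,
\[
w_0\lesssim\ell\,(f_1+f_2+S_0)+2^{-\ell/4}(w_1+w_2).
\]
\end{thm}

\subsection{Preliminaries}

We use that $\E|Ag|\asymp\|A\|_\HS$ for every matrix $A$. We also use Sudakov's inequality and its dual form \cite[section 3.3]{LT91}. These state that for a bounded set $K$, a seminorm $\|\cdot\|_\circ$, and the Euclidean unit ball $B$,
\begin{equation}
\label{eq:sud}
\eps\sqrt{\log N(K,|\cdot|,\eps)}\lesssim\E\sup_{\xi\in K}\langle g,\xi\rangle,\qquad
\eps\sqrt{\log N(B,\|\cdot\|_\circ,\eps)}\lesssim\E\|g\|_\circ.
\end{equation}
The probabilistic part of chaining is the usual union bound.

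\begin{lem}
\label{lem:union}
Let $L\ge1$, and let $V_n$, $n\ge0$, be sets of vectors with $\log|V_n|\le L2^n$. There is a random variable $\Lambda$ with $\E\Lambda\lesssim1$ such that $|\langle g,\xi\rangle|\le\Lambda\sqrt{L2^n}\,|\xi|$ for all $n$ and all $\xi\in V_n$.
\end{lem}

\begin{proof}
For the least such $\Lambda$ and $t\ge2$, we have $\P[\Lambda>t]\le\sum_n2e^{L2^n(1-t^2/2)}\lesssim e^{-t^2/4}$.
\end{proof}

Convexity enters through one elementary fact. If $c$ is the point of least Euclidean norm in a closed convex set and $y$ is any point of that set, then $\langle c,y-c\rangle\ge0$, so
\begin{equation}
\label{eq:pyth}
|y-c|^2\le|y|^2-|c|^2.
\end{equation}
The next lemma is Talagrand's theorem on $2$-convex bodies \cite[section 4.1]{Tal14}, combined with \eqref{eq:sud}. We include a short proof.

\begin{lem}
\label{lem:tal}
Let $\|\cdot\|_\circ$ be a seminorm with $M:=\E\|g\|_\circ>0$. There are successively finer partitions $\mathcal B_0=\{B\},\mathcal B_1,\ldots$ of $B$ with $\log|\mathcal B_n|\lesssim2^n$ and
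\[
\sum_{n\ge0}2^n\Delta_n(z)^2\lesssim M^2\quad\text{for all }z\in B,
\]
where $\Delta_n(z)$ is the $\|\cdot\|_\circ$-diameter of the cell of $\mathcal B_n$ containing $z$.
\end{lem}

\begin{proof}
Fix $z\in B$. The function $\phi(\rho):=\min\{|y|^2:\|z-y\|_\circ\le\rho\}$ is nonincreasing, with values in $[0,1]$. Put $\beta(\rho):=\phi(\rho/4)-\phi(4\rho)$. We construct pairs $(c_n,\rho_n)$ with $\|z-c_n\|_\circ\le\rho_n$. As $\|z\|_\circ\le\sqrt{\pi/2}\,M$, we can start from $c_0=0$ and $\rho_0=2M$.

Let $c$ be the point of least norm in $\{y:\|y-c_n\|_\circ\le2\rho_n\}$, and let $y$ attain $\phi(\rho_n/4)$. Then $y$ lies in this set and $|c|^2\ge\phi(4\rho_n)$. Hence $|y-c|^2\le\beta(\rho_n)$ by \eqref{eq:pyth}. Set $u_n:=2^n\rho_n^2$. If $M^2\beta(\rho_n)\le u_n$, then $y\in c+M^{-1}\sqrt{u_n}\,B$. By \eqref{eq:sud}, this ball has a $\rho_n/4$-net for $\|\cdot\|_\circ$ of size at most $e^{C2^n}$, which we fix depending only on $n,c_n,\rho_n$. Let $c_{n+1}$ be a point of the net nearest to $y$, and let $\rho_{n+1}=\rho_n/2$. If instead $M^2\beta(\rho_n)>u_n$, we call $n$ \emph{idle} and set $(c_{n+1},\rho_{n+1})=(c_n,\rho_n)$.

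The sum of $u_n$ over the idle $n$ with $\rho_n=\rho$ is at most $2M^2\beta(\rho)$. As the radii are dyadic multiples of $M$, the sum over all idle $n$ is at most $8M^2$. Since $u_{n+1}\le u_n/2+2u_n\mathbf 1_{n\text{ idle}}$, it follows that $\sum_nu_n\lesssim M^2$. Let $\mathcal B_n$ be the partition according to the values of $(c_k,\rho_k)_{k\le n}$. Then $\Delta_n\le2\rho_n$ and $\log|\mathcal B_n|\lesssim2^n$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:key}}

We may assume that $T\ne0$. Let $H=H_1\oplus H_2$. For $z=(x,y)$ and $z'=(x',y')$ in $H$, define
\[
q(z):=T(\cdot,x,y),\qquad D(z)z':=T(\cdot,x,y')+T(\cdot,x',y).
\]
Then $D(z):H\to H_0$ depends linearly on $z$, and
\[
q(z+z')=q(z)+D(z)z'+q(z'),\qquad q(z)=\tfrac12D(z)z.
\]
Set $\sigma:=\max(f_1,f_2)$ and $\|z\|_\circ:=\|D(z)\|$. As $D(z)$ consists of the two blocks $T_1(x)$ and $T_2(y)$, we have
\[
\|D(z)\|_\HS\le\sigma|z|,\qquad M:=\E\|g\|_\circ\le w_1+w_2.
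\]
Moreover, $w_0=2\,\E\sup_{|z|\le1}\langle g,q(z)\rangle$. It thus suffices to show that
\begin{equation}
\label{eq:goal}
\E\max_{z\in Z}\langle g,q(z)\rangle\lesssim\ell(\sigma+S_0)+\sqrt\ell\,2^{-\ell/2}M
\end{equation}
for every finite subset $Z\ni0$ of the unit ball of $H$. Let $\mathcal B_n$ and $\Delta_n$ be given by Lemma~\ref{lem:tal}.

\medskip
\noindent\emph{Step 1: the partitions.}
We construct successively finer partitions $\mathcal C_n$ of $Z$, starting from $\mathcal C_0=\{Z\}$. Along with them we define, for each $z\in Z$, subspaces $\{0\}=E_0\subset E_1\subset\cdots$ of $H$.

Suppose $\mathcal C_n$ is given, and let $C_n(z)$ be the cell containing $z$. Let $z_n$ be the point of least Euclidean norm in $\conv C_n(z)$; in particular $z_0=0$. Let $E_{n+1}$ be spanned by $E_n$ and the top $2^n$ right singular vectors of $D(z_n)$, chosen once for the whole cell. If $2^n\ge\dim H$, this means that $E_{n+1}=H$. Let $Q_n$ be the orthogonal projection on $E_{n+1}\cap E_n^\perp$. It has rank at most $2^n$ and is constant on $C_n(z)$. Let $b_n(z)$ be the least element of $\{1,2^{-1},\ldots,2^{-n}\}$ that is at least $|Q_nz|$.

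We obtain $\mathcal C_{n+1}$ by splitting each cell of $\mathcal C_n$ successively according to:
\begin{enumerate}[(i)]
\item the cell of $\mathcal B_{n+1}$ that contains $z$;
\item the value of $b_n(z)$;
\item for each $k\le n$, the piece that contains $Q_kz$ in a fixed partition of the ball of radius $b_k$ in the range of $Q_k$ into at most $(5\cdot2^{\ell+n-k})^{2^k}$ pieces of diameter at most $2^{-\ell-n+k}b_k$.
\end{enumerate}
The partitions in (iii) exist by the volume bound, and $Q_k$ and $b_k$ are constant on each set that is being split. The logarithm of the number of parts of one cell is at most
\[
C2^n+\log(n+1)+\sum_{k\le n}2^k(\ell+n-k+2)\lesssim\ell2^n.
\]
Consequently $\log|\mathcal C_n|\lesssim\ell2^n$. Since $Z$ is finite and eventually $E_n=H$, condition (iii) ensures that $z_n=z$ for all large $n$.

From now on we suppress $z$ in $\Delta_n(z)$ and $b_n(z)$. Passing to the convex hull does not change the diameter of a set in any seminorm. Together with \eqref{eq:pyth}, this gives for $m\ge n\ge k$
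\begin{gather}
|z_m-z_n|^2\le|z_m|^2-|z_n|^2,\qquad\|z_m-z_n\|_\circ\le\Delta_n,\label{eq:p1}\\
|Q_k(z_{n+2}-z_{n+1})|\le2^{-\ell-n+k}b_k.\label{eq:p2}
\end{gather}
The first inequality telescopes. The projections $Q_k$ are mutually orthogonal, and $b_k\le\max(2|Q_kz|,2^{-k})$. Therefore
\begin{equation}
\label{eq:p3}
\sum_{n\ge0}|z_{n+j}-z_n|^2\le j\quad(j\ge1),\qquad\quad\sum_{k\ge0}b_k^2\le6.
\end{equation}
Finally, we expand $q(z_{n+2})-q(z_{n+1})$ around $z_n$ and sum over $n$ to obtain
\begin{equation}
\label{eq:expand}
q(z)=\sum_{n\ge0}D(z_n)(z_{n+2}-z_{n+1})+\sum_{n\ge0}q(z_{n+2}-z_n)-\sum_{n\ge1}q(z_{n+1}-z_n).
\end{equation}
The $n$th term of each sum is determined by the cell $C_{n+2}(z)$.

\medskip
\noindent\emph{Step 2: singular values.}
Let $s_1\ge s_2\ge\cdots$ denote singular values, extended by zeros. Put
\[
\kappa_n:=s_{2^n+1}(D(z_n)),\qquad\kappa^2:=\sum_{n\ge0}2^n\kappa_n^2.
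\]
Then $\kappa_0=0$. For $n\ge1$, write $D(z_n)=D(z)-D(z_{n+\ell}-z_n)-D(z-z_{n+\ell})$. The inequalities $s_{i+j-1}(A+A')\le s_i(A)+s_j(A')$ and $s_j(A)\le j^{-1/2}\|A\|_\HS$ yield
\[
\kappa_n\le s_{2^{n-1}+1}(D(z))+2^{-(n-1)/2}\sigma|z_{n+\ell}-z_n|+\Delta_{n+\ell}.
\]
We have $\sum_{n\ge1}2^ns_{2^{n-1}+1}(D(z))^2\lesssim\|D(z)\|_\HS^2\le\sigma^2$. By \eqref{eq:p3} and Lemma~\ref{lem:tal},
\begin{equation}
\label{eq:kappa}
\kappa\lesssim\sqrt\ell\,\sigma+2^{-\ell/2}M.
\end{equation}

\medskip
\noindent\emph{Step 3: the linear terms.}
The restriction of $D(z_n)$ to $E_{n+1}^\perp$ has norm at most $\kappa_n$. The range of $Q_k$ lies in $E_k^\perp$, so for $1\le k\le n$
\[
\|D(z_n)Q_k\|\le\|D(z_{k-1})Q_k\|+\|z_n-z_{k-1}\|_\circ\le\kappa_{k-1}+\Delta_{k-1}.
\]
The final bound also holds for $k=0$ if we set $\kappa_{-1}:=0$ and $\Delta_{-1}:=\Delta_0$. As $\sum_{k\le n}Q_k$ is the projection on $E_{n+1}$, we obtain from \eqref{eq:p2}
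\[
|D(z_n)(z_{n+2}-z_{n+1})|\le\kappa_n|z_{n+2}-z_{n+1}|+\sum_{k\le n}2^{-\ell-n+k}b_k(\kappa_{k-1}+\Delta_{k-1}).
\]
Multiply by $2^{n/2}$ and sum over $n$. Using $\sum_{n\ge k}2^{k-n/2}\lesssim2^{k/2}$, the Cauchy--Schwarz inequality and \eqref{eq:p3}, we find
\[
\sum_{n\ge0}2^{n/2}|D(z_n)(z_{n+2}-z_{n+1})|\lesssim\kappa+2^{-\ell}(\kappa+M).
\]
Now \eqref{eq:kappa} and Lemma~\ref{lem:union} with $L\asymp\ell$ give
\begin{equation}
\label{eq:lin}
\E\max_{z\in Z}\sum_{n\ge0}|\langle g,D(z_n)(z_{n+2}-z_{n+1})\rangle|\lesssim\ell\sigma+\sqrt\ell\,2^{-\ell/2}M.
\end{equation}

\medskip
\noindent\emph{Step 4: the quadratic terms.}
As $K_0$ is symmetric, its covering number is at least $2$ whenever $\eps<\sup_{\xi\in K_0}|\xi|$. Hence $\sup_{\xi\in K_0}|\xi|\lesssim S_0$. By the definition of $S_0$, there are thus maps $\pi_k:K_0\to K_0$ with at most $2^{2^k}$ values such that $\pi_0=0$ and $|\xi-\pi_k\xi|\lesssim2^{-k/2}S_0$.

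Let $j\in\{1,2\}$, and suppose that $\eta:=z_{n+j}-z_n\ne0$. Then $\xi:=q(\eta)/|\eta|^2$ belongs to $K_0$. For given $n$ and $j$, it takes at most $|\mathcal C_{n+2}|$ values as $z$ varies. With $m:=\max(n-\ell,0)$, write
\[
\xi=\pi_m\xi+\sum_{k=m}^{n-1}(\pi_{k+1}\xi-\pi_k\xi)+(\xi-\pi_n\xi).
\]
We apply Lemma~\ref{lem:union} twice: with $L\asymp1$ to all values of $\pi_k$ and $\pi_{k+1}-\pi_k$ at level $k$, and with $L\asymp\ell$ to the remainders $\xi-\pi_n\xi$ at level $n$. Let $\Lambda$ be the larger of the two resulting variables. The first term vanishes if $m=0$, and otherwise $|\pi_m\xi|\lesssim|\xi|+2^{-m/2}S_0$. The sum has at most $\ell$ terms. Thus, simultaneously for all $z$, $n$ and $j$,
\[
|\langle g,\xi\rangle|\lesssim\Lambda\big(2^{(n-\ell)/2}|\xi|+\ell S_0\big).
\]
Since $|q(\eta)|\le\|\eta\|_\circ|\eta|\le\Delta_n|\eta|$ by \eqref{eq:p1}, it follows that
\[
|\langle g,q(\eta)\rangle|\lesssim\Lambda\big(2^{-\ell/2}\,2^{n/2}\Delta_n|\eta|+\ell S_0|\eta|^2\big).
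\]
We sum over $n$ using Cauchy--Schwarz, \eqref{eq:p3} and Lemma~\ref{lem:tal}. This gives
\begin{equation}
\label{eq:quad}
\E\max_{z\in Z}\sum_{j=1}^2\sum_{n\ge0}|\langle g,q(z_{n+j}-z_n)\rangle|\lesssim2^{-\ell/2}M+\ell S_0.
\end{equation}
Combining \eqref{eq:expand}, \eqref{eq:lin} and \eqref{eq:quad} proves \eqref{eq:goal}. \qed

\section{Symmetry}
\label{sec:sym}

Theorem~\ref{thm:key} remains true when the indices $0,1,2$ are permuted. We now solve the resulting system of inequalities.

\subsection{The three contractions}

Theorem~\ref{thm:main1} is a special case of the following statement.

\begin{thm}
\label{thm:sym}
For every trilinear form, $w_0+f_0\asymp w_1+f_1\asymp w_2+f_2$.
\end{thm}

We first check that each of these sums dominates the elementary quantities. The two-stage covering used here is familiar from the study of Gaussian chaoses \cite{Lat06}.

\begin{lem}
\label{lem:easy}
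We have $f_i\lesssim w_j$ for $i\ne j$, and $S_i\lesssim w_j+f_j$ for all $i,j$.
\end{lem}

\begin{proof}
The case $i=j$ is Sudakov's inequality, so we may assume that $i=0$ and $j=1$. If $|a|\le1$, then $w_1\ge\E|T(a,g,\cdot)|\gtrsim\|T_0(a)\|_\HS$. This proves the first claim.

By \eqref{eq:sud}, the unit ball of $H_1$ has an $\eps$-net for the seminorm $\|T_1(\cdot)\|$ with at most $e^{Cw_1^2/\eps^2}$ points. Each point of $K_0$ is within distance $\eps$ of an ellipsoid $\{T(\cdot,x,y):|y|\le1\}$ with $x$ in this net. The expected supremum of $\langle g,\cdot\rangle$ over such an ellipsoid is at most $\|T_1(x)\|_\HS\le f_1$, so it has an $\eps$-net with at most $e^{Cf_1^2/\eps^2}$ points. Therefore $\log N(K_0,|\cdot|,2\eps)\lesssim(w_1^2+f_1^2)/\eps^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sym}]
Fix $j$ and let $W:=\max_iw_i$. Apply Theorem~\ref{thm:key} to an index that attains this maximum. By Lemma~\ref{lem:easy},
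\[
W\le C\ell\,(w_j+f_j)+C2^{-\ell/4}W.
\]
If $\ell$ is a sufficiently large universal constant, the last term is at most $W/2$. Hence $W\lesssim w_j+f_j$. Lemma~\ref{lem:easy} also gives $\max_if_i\lesssim w_j+f_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main1}]
By \eqref{eq:dict}, the claim is that $w_0+f_0\asymp w_1+f_1$. If $X$ is symmetric, then $f_1=f_2\lesssim w_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main2}]
Let $R:=\sigma(X)+S(X)$. The bound $R\lesssim w_0$ follows from Lemma~\ref{lem:easy} and \eqref{eq:sud}. Theorem~\ref{thm:sym} gives $w_1+w_2\lesssim w_0+v(X)$, so Theorem~\ref{thm:key} becomes
\[
w_0\le C\ell R+C2^{-\ell/4}(w_0+v(X)).
\]
Choose $\ell\asymp\log(2+v(X)/R)$ such that $C2^{-\ell/4}\le\min\{1/2,R/v(X)\}$.
\end{proof}

\subsection{Independent blocks}

We need two standard facts on maxima \cite[Lemmas 2.3 and 2.4]{vH17}. Let $\tau_1\ge\tau_2\ge\cdots\ge0$ and $\tau:=\max_j\tau_j\sqrt{\log(j+1)}$. If $\varphi_j$ are $\tau_j$-Lipschitz functions and $Y_j\sim N(0,\tau_j^2)$ are independent, then
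\begin{equation}
\label{eq:max}
\E\max_j\varphi_j(g)\le\max_j\E\varphi_j(g)+C\tau,\qquad\quad\tau\lesssim\E\max_j|Y_j|.
\end{equation}
The first inequality uses Gaussian concentration.

\begin{proof}[Proof of Theorem \ref{thm:main3}]
The lower bound holds because $\|X_{IJ}\|\le\|X\|$ and $\sigma(X)\lesssim\E\|X\|$.

For the upper bound, suppose first only that $X=[X_1\ \cdots\ X_m]$ consists of independent groups of columns. Define
\[
\varphi_j(x):=\|\E X_j^*xx^*X_j\|^{1/2}=\sup_{|y|\le1}\|\langle x,X_jy\rangle\|_{L^2},\qquad\tau_j:=\sup_{|x|\le1}\varphi_j(x),
\]
and order the groups so that $\tau_j$ is nonincreasing. By independence, the matrix $\sum_kA_k^*xx^*A_k=\E X^*xx^*X$ is block diagonal, with norm $\max_j\varphi_j(x)^2$. Theorem~\ref{thm:main1} and \eqref{eq:max} give
\[
\E\|X\|\lesssim\|\E XX^*\|^{1/2}+\max_j\E\varphi_j(g)+\tau.
\]
The reverse inequality in Theorem~\ref{thm:main1}, applied to $X_j$, shows that $\E\varphi_j(g)\lesssim\E\|X_j\|+v(X)$. For suitable unit vectors $x_j,y_j$, the variables $\langle x_j,X_jy_j\rangle$ are independent with variances $\tau_j^2$. Hence $\tau\lesssim\E\max_j\|X_j\|$, and
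\begin{equation}
\label{eq:col}
\E\|X\|\lesssim\|\E XX^*\|^{1/2}+\E\max_j\|X_j\|+v(X).
\end{equation}

Now let all blocks $X_{IJ}$ be independent, and let $Y:=X_1\oplus\cdots\oplus X_m$. Then $\|Y\|=\max_j\|X_j\|$, $\E Y^*Y=\E X^*X$ and $v(Y)=v(X)$. The rows of $Y$ split into independent groups, each of which is one block $X_{IJ}$ padded with zeros. Applying \eqref{eq:col} to $Y^*$ gives
\[
\E\max_j\|X_j\|\lesssim\|\E X^*X\|^{1/2}+\E\max_{I,J}\|X_{IJ}\|+v(X),
\]
and the first assertion follows.

For independent columns we have $\E XX^*=\sum_j\Sigma_j$, $\|\E X^*X\|=\max_j\operatorname{Tr}\Sigma_j$ and $v(X)^2=\max_j\|\Sigma_j\|\le\sigma(X)^2$. The remaining claims follow from $\E|X_j|\asymp\sqrt{\operatorname{Tr}\Sigma_j}$ and \eqref{eq:max}.
\end{proof}

\subsection{Discussion}

The parameter $v(X)$ cannot be removed from any of our three theorems. For Theorem~\ref{thm:main1}, this is seen by replacing $X$ with $X\otimes I_m$, which preserves the norm and multiplies $v(X)$ by $\sqrt m$. The following examples concern Theorems~\ref{thm:main2} and~\ref{thm:main3}.

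\begin{example}
\label{ex:ellipsoid}
Any finite Gaussian process can be placed on the diagonal of a matrix. Let $\mathcal E:=\{a\in\R^n:\sum_kka_k^2\le1\}$, choose a finite set $F\subset\mathcal E$ with $\mathcal E\subset2\conv F$, and let $X:=\mathrm{diag}(\langle a,g\rangle)_{a\in F}$. Then $\sigma(X)\le1$ and $K_0\subset\mathcal E$. Comparing volumes in the first $\eps^{-2}$ coordinates gives $\log N(\mathcal E,|\cdot|,\eps)\lesssim\eps^{-2}$, so $S(X)\lesssim1$. However,
\[
\E\|X\|\asymp\E\bigg(\sum_{k\le n}\frac{g_k^2}{k}\bigg)^{1/2}\asymp\sqrt{\log n}.
\]
\end{example}

\begin{example}
Index the rows by the subsets $I\subset\{1,\ldots,n\}$ of size $k=\lceil\log n\rceil$. Let $X=[X_1\ \cdots\ X_n]$ with $X_j=g_j\,\mathrm{diag}(\mathbf 1_{j\in I})_I$. Then $\sigma(X)$ and $\E\max_j\|X_j\|$ are both of order $\sqrt{\log n}$. On the other hand, $\|X\|^2$ is the sum of the $k$ largest $g_j^2$, so $\E\|X\|\asymp\log n$.
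\end{example}

We do not know whether the logarithm in Theorem~\ref{thm:main2} can be replaced by a function of slower growth, and we have no closed formula for $S(X)$ in general. A natural question concerns the weak variance $\sigma_*(X):=\sup_{|x|,|y|\le1}\|\langle x,Xy\rangle\|_{L^2}$. The bound $\E\|X\|\lesssim\sigma(X)+\sigma_*(X)\sqrt{\log d}$ is known to be false \cite[section 8]{BBvH23}. Does it become true after adding $v(X)$ to the right-hand side? Theorem~\ref{thm:main2} reduces this question to a covering estimate at a single scale, which we leave open.

\section{Unconditional norms}
\label{sec:geom}

We return to independent entries. A comparison between the natural distances of the two processes in Theorem~\ref{thm:main4} would prove the upper bound, but such a comparison is false \cite[section 4.3]{vH17}. We will use the deformed process only to find out which coordinates matter at each scale. Once these are known, a dimension count controls what remains.

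\subsection{A general result}

Let $r\ge2$, and let $b_{\mathbf i}\ge0$ be indexed by $\mathbf i=(i_1,\ldots,i_r)$ with $i_l\le d_l$. Put $J:=\{(l,i):l\le r,\ i\le d_l\}$. For $z\in\R^J$, define
\[
p_{\mathbf i}(z):=b_{\mathbf i}\,z_{1,i_1}\cdots z_{r,i_r},\qquad
\psi_{l,i}(z):=\operatorname{sign}(z_{l,i})\bigg(\sum_{\mathbf i:\,i_l=i}p_{\mathbf i}(z)^2\bigg)^{1/2}.
\]
The Gaussian tensor with independent entries $b_{\mathbf i}g_{\mathbf i}$ defines the multilinear form $X(z):=\sum_{\mathbf i}g_{\mathbf i}p_{\mathbf i}(z)$, and $\psi$ is the analogue of the deformation map of \cite{vH17}. Theorem~\ref{thm:main4} is the case $r=2$ of the following result.

\begin{thm}
\label{thm:chevet}
Let $U\subset\R^J$ be nonempty, bounded, and invariant under changes of signs of the coordinates. Let $W_l:=\E\sup_{z\in U}\sum_ig_i\psi_{l,i}(z)$. Then
\[
\frac1{\sqrt2}\max_lW_l\le\E\sup_{z\in U}X(z)\lesssim\sqrt{\log r}\,\sum_lW_l.
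\]
\end{thm}

For a large class of norms, this takes the original form of Lata{\l}a's conjecture. A norm that is invariant under sign changes is called \emph{$2$-convex} if $\|(\sum_ky_k^2)^{1/2}\|^2\le\sum_k\|y_k\|^2$ for all vectors $y_k$, where the operations on the left are coordinatewise. Examples are the $\ell_q$ norms with $2\le q\le\infty$ and their iterated mixed norms. An \emph{$l$-fiber} of a tensor is a vector obtained by fixing all indices but the $l$th.

\begin{cor}
\label{cor:fiber}
Let $\|\cdot\|_l$ be $2$-convex norms on $\R^{d_l}$ in which the coordinate vectors have norm one. Let $U$ be the product of their dual unit balls, and let $\Phi$ be the maximum of $\|y\|_l$ over all $l$ and all $l$-fibers $y$ of $(b_{\mathbf i}g_{\mathbf i})$. Then
\[
\E\Phi\le\E\sup_{z\in U}X(z)\lesssim r\sqrt{\log r}\;\E\Phi.
\]
\end{cor}

\begin{proof}
The coordinate vectors lie in the dual balls, which gives the lower bound. By $2$-convexity $\|\cdot\|_l\le|\cdot|$, so the dual balls lie in the Euclidean unit balls. For $z\in U$ and $\mathbf j=(i_2,\ldots,i_r)$, the numbers $c_{\mathbf j}:=z_{2,i_2}\cdots z_{r,i_r}$ therefore satisfy $\sum_{\mathbf j}c_{\mathbf j}^2\le1$. Hence
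\[
\sum_ig_i\psi_{1,i}(z)\le\bigg\|\bigg(\sqrt{\sum\nolimits_{\mathbf j}c_{\mathbf j}^2b_{i\mathbf j}^2g_i^2}\bigg)_i\bigg\|_{l=1}\le\max_{\mathbf j}\|(b_{i\mathbf j}g_i)_i\|_{l=1}.
\]
The variables in this maximum have the same laws as the norms of the $1$-fibers, and the latter are independent. The union of any events of probabilities $\alpha_{\mathbf j}$ has probability at most $\min(1,\sum\alpha_{\mathbf j})$. For independent events it has at least half this probability. Integrating the tails gives $W_1\le2\,\E\Phi$, and the same holds for each $W_l$.
\end{proof}

This contains the $\ell_p\to\ell_q$ estimate for $p\le2\le q$ with universal constants \cite{LS25,BMM26}, as well as the case of Euclidean injective norms \cite{DW26}.

\subsection{Polynomial images}

The image of $\R^k$ under a polynomial map can be covered locally as if it were a subspace of dimension proportional to $k$. Entropy bounds for such sets are classical \cite{YC04}. We need one that does not involve the ambient dimension, and we obtain it by a rank argument in the style of Alon \cite{Alo09}.

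\begin{lem}
\label{lem:poly}
Let $P$ be a polynomial map of degree at most $r$ from $\R^k$ to a Euclidean space, where $r\ge2$. The intersection of $P(\R^k)$ with any ball of radius $\rho$ has a $\rho/8$-net with at most $e^{Ck\log r}$ points.
\end{lem}

\begin{proof}
Let $P(t_1),\ldots,P(t_n)$, $n\ge2$, lie in the ball and have mutual distances larger than $\rho/8$. Put $m:=\lceil256\log n\rceil$ and
\[
h_a(t):=\bigg(1-\frac{|P(t)-P(t_a)|^2}{4\rho^2}\bigg)^m.
\]
Then $h_a(t_a)=1$, while $0\le h_a(t_b)\le e^{-m/256}\le1/n$ for $a\ne b$. The matrix $(h_a(t_b))$ is strictly diagonally dominant, so the polynomials $h_a$ are linearly independent. Their degrees are at most $2rm$, and therefore
\[
n\le\binom{k+2rm}{k}\le\bigg(e+\frac{2erm}{k}\bigg)^k.
\]
For $u:=k^{-1}\log n$ this reads $e^u\le e+Cru$, which implies $u\lesssim\log r$.
\end{proof}

Next we show that approximation by such sets can take the place of approximation by finite sets in the generic chaining. This is a chaining version of Carl's inequality between widths and entropy numbers \cite{Car81}.

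\begin{lem}
\label{lem:carl}
Let $L\ge1$. Let $V_n$, $n\ge0$, be nonempty subsets of a Euclidean space such that the intersection of $V_n$ with any ball of radius $\rho$ has a $\rho/8$-net with at most $e^{L2^n}$ points. If every $\xi\in K$ satisfies
\[
|\xi|+\sum_{n\ge0}2^{n/2}\operatorname{dist}(\xi,V_n)\le W,
\]
then $\E\sup_{\xi\in K}\langle g,\xi\rangle\lesssim\sqrt L\,W$.
\end{lem}

\begin{proof}
Fix $\xi\in K$ and let $a_n:=\operatorname{dist}(\xi,V_n)$. We define pairs $(c_n,\rho_n)$ with $|\xi-c_n|\le\rho_n$, starting from $(0,W)$. If $a_n\ge\rho_n/4$, we leave the pair unchanged. Otherwise, some point of $V_n$ is within $\rho_n/4$ of $\xi$, and it lies in the ball of radius $2\rho_n$ about $c_n$. Fix a $\rho_n/4$-net of the intersection of this ball with $V_n$, with at most $e^{L2^n}$ points. Choose $c_{n+1}$ in this net within distance $\rho_{n+1}:=\rho_n/2$ of $\xi$.

In both cases $\rho_{n+1}\le\rho_n/2+4a_n$, so $\sum_n2^{n/2}\rho_n\lesssim W$. Thus $\xi=\sum_n(c_{n+1}-c_n)$ with $|c_{n+1}-c_n|\le2\rho_n$. As $\xi$ varies, the $n$th increment takes at most $\prod_{k\le n}(1+e^{L2^k})\le e^{4L2^n}$ values. It remains to apply Lemma~\ref{lem:union}.
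\end{proof}

\subsection{Proof of Theorem \ref{thm:chevet}}

For the lower bound, fix $l$. By sign invariance, $W_l$ is unchanged if we restrict the supremum to those $z\in U$ with $z_{m,i}\ge0$ for all $m\ne l$ and all $i$. For such $z$, the slice $(p_{\mathbf i}(z))_{\mathbf i:\,i_l=i}$ is $\psi_{l,i}(z)$ times a unit vector with nonnegative entries. Two such unit vectors $e,e'$ have $\langle e,e'\rangle\in[0,1]$, so that $(\alpha-\alpha')^2\le2|\alpha e-\alpha'e'|^2$ for all real $\alpha,\alpha'$. Summing over the slices, we obtain
\[
\sum_i(\psi_{l,i}(z)-\psi_{l,i}(z'))^2\le2|p(z)-p(z')|^2.
\]
The Sudakov--Fernique inequality now gives $W_l\le\sqrt2\,\E\sup_{z\in U}X(z)$.

For the upper bound, let $W:=\E\sup_{z\in U}\langle g,\psi(z)\rangle\le\sum_lW_l$. By sign invariance,
\[
|p(z)|\le|\psi(z)|\le\|\psi(z)\|_{\ell_1}\le\sqrt{\pi/2}\,W\quad\text{for all }z\in U.
\]
The majorizing measure theorem \cite[Theorem 2.4.1]{Tal14} provides sets $F_n\subset\R^J$ with $|F_n|\le2^{2^n}$ and
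\[
\sup_{z\in U}\sum_{n\ge0}2^{n/2}\operatorname{dist}(\psi(z),F_n)\lesssim W.
\]
For $y\in\R^J$, let $I_n(y)\subset J$ index the $\min(2^n,|J|)$ coordinates of $y$ that are largest in absolute value, with ties broken by a fixed rule. We write $y_I$ for the projection of $y$ on the coordinate subspace $\R^I$. Define
\[
V_n:=\bigcup_{y\in F_n}p\big(\R^{I_n(y)}\big).
\]
By Lemma~\ref{lem:poly}, these sets satisfy the covering hypothesis of Lemma~\ref{lem:carl} with $L\asymp\log r$.

Fix $z\in U$ and write $\psi=\psi(z)$. Let $y\in F_n$ be nearest to $\psi$, and put $I:=I_n(y)$ and $I':=I_n(\psi)$. The vector $p(z_I)$ arises from $p(z)$ by deleting every slice whose index $(l,i)$ is not in $I$. Hence
\[
\operatorname{dist}(p(z),V_n)\le|p(z)-p(z_I)|\le|\psi_{I^c}|.
\]
Since $|y_{I^c}|\le|y_{I'^c}|$, the triangle inequality gives
\[
|\psi_{I^c}|\le2|\psi-y|+|\psi_{I'^c}|\le2\operatorname{dist}(\psi,F_n)+\sum_{m\ge n}2^{m/2}\psi^*_{2^m},
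\]
where $\psi^*_1\ge\psi^*_2\ge\cdots$ are the absolute values of the coordinates of $\psi$, extended by zeros. Consequently
\[
\sum_{n\ge0}2^{n/2}\operatorname{dist}(p(z),V_n)\lesssim W+\sum_{m\ge0}2^m\psi^*_{2^m}\lesssim W+\|\psi\|_{\ell_1}\lesssim W.
\]
Lemma~\ref{lem:carl}, applied to $K=p(U)$, completes the proof. \qed

\end{document}
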